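\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\overline{\Gamma}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1.}}

\begin{document}

\title[Hyperbolic manifolds of nearly minimal diameter]{Random covers with communities and the minimal diameter of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed hyperbolic $d$-manifold of volume $v$ has diameter at least $(\log v)/(d-1)-O(1)$. Budzinski, Curien and Petri showed that this bound is asymptotically sharp for surfaces. We show that it is sharp in every dimension: there are closed hyperbolic $d$-manifolds of volume $(1+o(1))v$ and diameter at most $(\log v+\log\log v)/(d-1)+O(1)$. They can be found among the finite covers of any closed hyperbolic surface, any closed hyperbolic $3$-manifold, and any closed arithmetic manifold of simplest type. We deduce that for $d\ge4$, the number of closed hyperbolic $d$-manifolds of diameter at most $D$ is $\exp\exp((d-1+o(1))D)$.

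The covers are built like random intersection graphs with communities, by gluing large deterministic blocks along a uniform bipartite matching. The proof explores this matching along subtrees that reflect hyperbolic distance.
\end{abstract}

\maketitle

\section{Introduction}

The diameter is a basic measure of how well connected a space is. When the local geometry is prescribed, the growth of balls forces a lower bound on it, and one may ask whether that bound can be attained. For $r$-regular graphs on $n$ vertices, the lower bound is $\log_{r-1}n-O(1)$. Bollob\'as and Fernandez de la Vega \cite{BF} proved that random regular graphs come close, with diameter $\log_{r-1}n+\log_{r-1}\log n+O(1)$. In hyperbolic space $\HH^d$, a ball of radius $D$ has volume $O(e^{(d-1)D})$. Every closed hyperbolic $d$-manifold $M$ therefore satisfies
\begin{equation}\label{eq:moore}
\diam M\ge \frac{\log \vol M}{d-1}-O(1).
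\end{equation}

Manifolds of logarithmic diameter have long been known. Congruence covers provide examples through their spectral gap \cite{Br}, but even with an optimal gap, the usual argument loses a factor of two in the diameter (see \cite{GK} for what it gives for typical distances). Young \cite{Yo} obtained many further examples from graphs of small diameter, again with a larger constant. Budzinski, Curien and Petri \cite{BCP} settled the case $d=2$: the minimal diameter in genus $g$ is $(1+o(1))\log g$.\footnote{We recall that Mathien and Petri have recently improved the error term for surfaces to $O(\log\log g)$, with a larger constant than ours. We have not been able to verify this reference.} They glue pairs of pants along a random cubic graph, and then let the boundary lengths grow. For $d\ge3$, Mostow rigidity rules out such a deformation. Keeping one block fixed does not work either, since the resulting tree of blocks grows at a rate strictly below $d-1$ \cite{Sa}. To our knowledge, it has remained open in every dimension $d\ge3$ whether the constant in \eqref{eq:moore} is sharp.

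In this paper, we show that it is, with the same second-order term as for random regular graphs. The construction follows the random intersection graph with communities of van der Hofstad, Komj\'athy and Vadon \cite{HKV}. In that model, blocks of arbitrary internal structure are glued through a bipartite configuration model, which carries all the randomness and is locally tree-like. Balls in the glued network do not correspond to balls in the configuration model, and are handled through irregular subtrees, called generalized neighborhoods. We use both ideas, with pieces of a hyperbolic manifold as the communities. The new feature is that the communities have polynomial size. A single generalized neighborhood then reproduces, up to a constant factor, the volume of a hyperbolic ball of radius proportional to $\log\vol M$, and a bounded number of such neighborhoods take us across the manifold.

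\head{Outline of the paper}
Section~\ref{s:model} defines the model, states the results and discusses them. Section~\ref{s:prelim} sets up the exploration of the matching. Section~\ref{s:random} proves the results on the random model, and Section~\ref{s:hyp} applies them to hyperbolic manifolds.

\head{Notational conventions}
Manifolds are connected, and $d\ge2$. We write whp for ``with probability tending to one as $n\to\infty$'', and take $n$ large throughout. Implicit constants may depend on the group, the manifold and the parameter $\eta$ below, but never on $n$, $v$ or $D$. A \emph{half-space} of $\HH^d$ is bounded by a totally geodesic hyperplane, and its \emph{cap} is its boundary at infinity. A group is \emph{virtually special} if a finite-index subgroup is the fundamental group of a compact special cube complex \cite{HW1}.

\section{Model and results}\label{s:model}

We first define the model for abstract groups, and then specialize to manifolds.

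\subsection{Definition of the random cover with communities}\label{ss:def}

\head{Intuitive model description}
Take a manifold with a non-separating two-sided hypersurface, and many copies of a large regular cover. Cut the copies along all lifts of the hypersurface. The pieces are the communities, and their boundary components are doors, which are exits or entrances according to the side they lie on. Now glue exits to entrances uniformly at random. The result is again a cover of the original manifold.

\head{Parameters}
Let $\Gamma$ be a finitely generated HNN extension
\begin{equation}\label{eq:hnn}
\Gamma=\langle G,t\mid t^{-1}ct=\varphi(c),\ c\in C\rangle,
\end{equation}
where $\varphi\colon C\to C'$ is an isomorphism between subgroups of $G$. Let $\gamma\mapsto\bar\gamma$ be a surjective homomorphism onto a finite group $\bG$, and let $N$ be a multiple of $|\bG|$. Let $\Omega$ be the disjoint union of $N/|\bG|$ copies of $\bG$. The group $G$ acts on $\Omega$ from the right by $\omega\cdot g=\omega\bar g$. We call the $G$-orbits \emph{communities}, the $C$-orbits \emph{exit doors} and the $C'$-orbits \emph{entrance doors}.

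\head{Matching the doors}
Let $\tau$ be chosen uniformly among the bijections $\Omega\to\Omega$ that satisfy
\begin{equation}\label{eq:equiv}
\tau(\omega\cdot c)=\tau(\omega)\cdot\varphi(c),\qquad \omega\in\Omega,\ c\in C.
\end{equation}
The images $\overline C$ and $\overline{C'}$ act freely on $\Omega$, and $\varphi$ induces an isomorphism between them, namely conjugation by $\bar t$. Thus $\tau$ consists of a uniform matching of exit doors to entrance doors, together with independent uniform choices among the $|\overline C|$ ways of identifying each matched pair. In the language of \cite{HKV}, doors are community roles, and a matched pair is an individual with two memberships.

By \eqref{eq:equiv}, setting $\omega\cdot t=\tau(\omega)$ extends the action of $G$ to an action of $\Gamma$ on $\Omega$. We call it the \emph{random action}.

\subsection{Notation and assumptions}\label{ss:asmp}

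\head{Lengths}
Fix a finite generating set of $\Gamma$ contained in $G\cup\{t\}$, and let $|\gamma|$ be the word length. Let $\ell\colon\Gamma\to[0,\infty)$ satisfy $\ell(1)=0$, $\ell(\gamma^{-1})=\ell(\gamma)$ and $\ell(\gamma\gamma')\le\ell(\gamma)+\ell(\gamma')$. For $x,y\in\Omega$, put
\[
\dist(x,y)=\inf\{\ell(\gamma)\colon x\cdot\gamma=y\},
\]
with $\inf\varnothing=\infty$.

\head{The Bass--Serre tree}
The tree $T$ of \eqref{eq:hnn} has the cosets $\gamma G$ as vertices and the cosets $\gamma C$ as oriented edges \cite{Se}. The edge $\gamma C$ has tail $\gamma G$ and head $\gamma tG$. Let $e$ be the edge $C$. Removing $e$ splits the vertices into two half-trees, $T^+\ni tG$ and $T^-\ni G$.

Under $\gamma\mapsto\gamma G$, an edge $(\gamma,\gamma t)$ of the Cayley graph maps to the edge $\gamma C$, and every other edge collapses to a vertex. In particular, $|\gamma^{-1}\gamma'|$ is at least the distance in $T$ between $\gamma G$ and $\gamma'G$.

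\begin{assumption}\label{asmp}
There are constants $h,c_0>0$ and $\kappa\ge1$ such that $|\gamma|\le\kappa(\ell(\gamma)+1)$ for all $\gamma$, and the following hold.
\begin{enumerate}[\upshape(A)]
\item Both $C$ and $C'$ have infinite index in $G$.
\item For every large $L$, there are at least $c_0e^{hL}$ elements $a\in\Gamma$ with $\ell(a)\le L$ whose half-trees $aT^+$ are pairwise disjoint subsets of $T^+$.
\item For every $R\ge1$, there is a quotient $\bG$ with $|\bG|\le e^{\kappa R}$ such that, whenever $|\gamma|\le R$, we have $\bar\gamma\in\overline C$ only if $\gamma\in C$, and $\bar\gamma=1$ only if $\gamma=1$.
\end{enumerate}
\end{assumption}

\head{Choice of the parameters}
Fix $\eta\in(0,1/20]$ and an integer $k\ge\max\{20,2\kappa^2/(h\eta)\}$. For a target size $n$, set
\begin{equation}\label{eq:param}
m=\bigl\lceil(n\log n)^{1/(2k)}\bigr\rceil,\qquad L=h^{-1}\log(2m/c_0),\qquad R=2\kappa(L+1).
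\end{equation}
Let $\bG$ be the quotient given by (C) for this $R$, and let $N$ be the least multiple of $|\bG|$ that is at least $n$. Since $L=(1+o(1))(\log n)/(2kh)$,
\begin{equation}\label{eq:sizes}
|\bG|\le n^\eta,\qquad n\le N\le n+n^\eta,\qquad 2kL=\frac{\log n+\log\log n}{h}+O(1).
\end{equation}

\subsection{Results}

\head{The random action}
Our first result bounds all distances at once.

\begin{theorem}[Diameter of the random action]\label{thm:action}
Under Assumption~\ref{asmp} and with the parameters above, whp the random action is transitive and
\[
\max_{x,y\in\Omega}\dist(x,y)\le\frac{\log n+\log\log n}{h}+O(1).
\]
\end{theorem}

\begin{proposition}[Local weak convergence]\label{prop:local}
In the same setting, for every fixed $\gamma\ne1$, the fraction of points of $\Omega$ fixed by $\gamma$ tends to zero in probability.
\end{proposition}

Both statements are proved in Section~\ref{s:random}.

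\head{Hyperbolic manifolds}
We can now state our main result.

\begin{theorem}[Covers of nearly minimal diameter]\label{thm:cover}
Let $M$ be a closed hyperbolic $d$-manifold with virtually special fundamental group, and let $\eta>0$. For every large $v$, there is a finite cover $M_v$ of $M$ with $v\le\vol M_v\le v+O(v^\eta)$ and
\[
\diam M_v\le\frac{\log v+\log\log v}{d-1}+O(1).
\]
The covers can be chosen so that, for every $r$, the proportion of the volume of $M_v$ where the injectivity radius is at most $r$ tends to zero as $v\to\infty$.
\end{theorem}

We prove Theorem~\ref{thm:cover} in Section~\ref{ss:proofs}. Its hypothesis holds for all closed hyperbolic surfaces \cite{HW1}, and for all closed hyperbolic $3$-manifolds by Agol's theorem \cite{Ag}, which builds on \cite{BW,KM,Wi}. It also holds for closed arithmetic hyperbolic manifolds of simplest type \cite{BHW,HW2}. These exist in every dimension, for instance from the form $x_1^2+\dots+x_d^2-\sqrt2\,x_0^2$ over $\Z[\sqrt2]$. Together with \eqref{eq:moore}, this gives the following.

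\begin{corollary}[Minimal diameter]\label{cor:min}
Fix $d\ge2$, and let $D_d(v)$ be the infimum of the diameters of closed hyperbolic $d$-manifolds of volume at least $v$. Then, as $v\to\infty$,
\[
\frac{\log v}{d-1}-O(1)\le D_d(v)\le\frac{\log v+\log\log v}{d-1}+O(1).
\]
\end{corollary}

\head{Counting by diameter}
For $d\ge3$, let $\nu_d(D)$ be the number of isometry classes of closed hyperbolic $d$-manifolds of diameter at most $D$. Young \cite{Yo} proved that $\nu_d(D)$ grows doubly exponentially. We identify the rate for $d\ge4$.

\begin{corollary}[Number of manifolds of bounded diameter]\label{cor:count}
For $d\ge3$,
\[
\liminf_{D\to\infty}\frac{\log\log\nu_d(D)}{D}\ge d-1.
\]
For $d\ge4$, the limit exists and equals $d-1$.
\end{corollary}

We prove Corollary~\ref{cor:count} in Section~\ref{ss:proofs} as well.

\subsection{Discussion}

\head{The size of the communities}
Each use of Assumption~\ref{asmp}(B) loses a constant factor of volume. With communities of fixed size, we would use it on the order of $\log n$ times, and lose a multiple of $\log n$ in the diameter. Condition (C) lets us take $L$ proportional to $\log n$, so that $2k$ uses suffice. The large communities cost nothing in the final step, because matched doors are also identified at random.

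\head{Related constructions}
Cutting and regluing along hypersurfaces goes back to Gromov and Piatetski-Shapiro \cite{GPS}, and underlies the free quotients and counting results of \cite{Lu,BGLM}. Growing neighborhoods of two points until they meet is the strategy of \cite{BF,BCP}. Our proof of (B) is in the spirit of the Schottky-type constructions of Bishop and Jones \cite{BJ}. Our proof of (C) combines the usual link between retractions and separability \cite{LR} with reduction modulo an integer, as in \cite{Bo}.

\head{Limitations}
We do not know whether the term $\log\log v$ can be removed. For $d=2$, we obtain diameter $\log g+\log\log g+O(1)$ along a sequence of genera whose consecutive ratios tend to one, but not in every genus.

\section{Preliminaries: exploring the matching}\label{s:prelim}

\subsection{Queries and collisions}

We reveal $\tau$ one door at a time. A \emph{query} takes a point $\omega$ and reveals either $\tau(\omega)$, if the exit door of $\omega$ is unrevealed, or $\tau^{-1}(\omega)$, if its entrance door is unrevealed. By \eqref{eq:equiv}, this reveals one exit door, one entrance door and their identification. Given the past, the outcome is uniform on the union of the unrevealed doors of the opposite kind.

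An exploration starts with at most two \emph{visited} communities, and a community becomes visited when the outcome of a query lies in it. A query is a \emph{collision} if its outcome lies in a community that was already visited. Doors and communities have at most $|\bG|\le N^{1/20}$ points. Hence, after $q$ queries, the conditional probability of a collision is at most
\begin{equation}\label{eq:coll}
\frac{(q+2)N^{1/20}}{N-qN^{1/20}}.
\end{equation}
If every query has conditional collision probability at most $p$, then a union bound shows that $Q$ queries produce $j$ or more collisions with probability at most $\binom Qjp^j$.

\subsection{Following edges of the tree}

Fix $\omega\in\Omega$. Seen from $\omega$, the vertex $\gamma G$ of $T$ corresponds to the community $\omega\cdot\gamma G$. The edge $\gamma C$ corresponds to the exit door $\omega\cdot\gamma C$ at its tail and to the entrance door $\omega\cdot\gamma tC'$ at its head, and these doors are matched by $\tau$. If we know the points $\omega\cdot\beta$ for all $\beta$ in the coset at one end of an edge, then revealing the door at that end tells us the same for the other end. We refer to this as \emph{following} the edge.

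Call an edge \emph{short} if it can be written as $\gamma C$ with $|\gamma|\le R/2$. Since $R\to\infty$, any fixed edge is short for large $n$.

\begin{lemma}[Distinct edges use distinct doors]\label{lem:doors}
For every $\omega$ and $\tau$, distinct short edges with a common tail correspond to distinct exit doors. Distinct short edges with a common head correspond to distinct entrance doors.
\end{lemma}

\begin{proof}
Let the edges be $\gamma C$ and $\gamma'C$ with $|\gamma|,|\gamma'|\le R/2$, and put $\beta=\gamma^{-1}\gamma'$. Then $\beta\notin C$ and $|\beta|\le R$, so $\bar\beta\notin\overline C$ by (C). If the tails agree, then $\beta\in G$. As $G$ acts through the free action of $\bG$, the points $\omega\cdot\gamma$ and $(\omega\cdot\gamma)\cdot\beta$ lie in different $C$-orbits. If the heads agree, then $t^{-1}\beta t\in G$, and its image lies outside $\bar t^{-1}\overline C\bar t=\overline{C'}$. So $\omega\cdot\gamma t$ and $\omega\cdot\gamma't=(\omega\cdot\gamma t)\cdot t^{-1}\beta t$ lie in different $C'$-orbits.
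\end{proof}

\subsection{The generalized neighborhood}

By (B) and \eqref{eq:param}, there is a set $A$ of exactly $2m$ elements with $\ell(a)\le L$ whose half-trees $aT^+$ are disjoint subsets of $T^+$. Let $K\subset T$ be the union of the paths from $G$ to $atG$, for $a\in A$.

\begin{lemma}[Shape of $K$]\label{lem:K}
The path from $G$ to $atG$ begins with $e$ and ends with the edge $aC$, traversed from tail to head. The vertices $atG$ are distinct leaves of $K$. All edges of $K$ are short, and there are at most $N^{1/20}$ of them.
\end{lemma}

\begin{proof}
We have $atG\in aT^+\subset T^+$ and $G\notin T^+$. So the path enters $T^+$ through $e$, and enters $aT^+$ through $aC$, whose head is $atG$. Paths to the other vertices $a'tG$ start and end outside $aT^+$, and so avoid it. This proves the first two claims.

A geodesic from $1$ to $a$ in the Cayley graph projects to a walk that crosses every edge between $G$ and $aG$. Each such edge, as well as $aC$, is thus of the form $\gamma C$ with $|\gamma|\le|a|\le R/2$. The number of edges is at most $2m(R/2+1)\le n^{1/40+o(1)}$.
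\end{proof}

\section{Proof of results on the random action}\label{s:random}

\subsection{Proof of Theorem~\ref{thm:action}}

Fix $x,y\in\Omega$. We show that
\begin{equation}\label{eq:pair}
\dist(x,y)\le2kL+O(1)\quad\text{with probability }1-o(N^{-2}),
\end{equation}
uniformly in $x$ and $y$. The theorem then follows from \eqref{eq:sizes} and a union bound.

At any stage of the exploration, call $\omega\in\Omega$ a \emph{tip} if its exit door is revealed, and the entrance door matched to it is the only revealed door of the community $\omega\cdot tG$. We call this community the \emph{head} of the tip. Put $u_j=100m^j$. We say that \emph{stage $j$ succeeds} if at its end we have $2u_j$ tips with distinct heads, of which $u_j$ are known to lie within distance $jL+O(1)$ of $x$, and the other $u_j$ within distance $jL+O(1)$ of $y$.

\head{Starting the exploration}
By (A), we can fix $g_1,\dots,g_{208}\in G$ in distinct left cosets of $C$. By Lemma~\ref{lem:doors}, the exit doors of the points $x\cdot g_i$ are distinct, and so are those of the points $y\cdot g_i$. We can therefore choose $104$ points of each kind whose $208$ exit doors are all distinct. Declare the communities of $x$ and $y$ visited, and query $\tau$ at these points.

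By \eqref{eq:coll}, each query is a collision with conditional probability at most $N^{-0.9}$. With probability $1-O(N^{-2.7})$, there are at most two collisions. A collision disqualifies the point being queried, and at most one earlier point whose head is hit. The remaining points, at least $100$ of each kind, are tips with distinct heads. So stage $0$ succeeds with probability $1-O(N^{-2.7})$.

\head{Growing the neighborhoods}
Suppose that stage $j<k$ has succeeded, and write $u=u_j$. We give each of the $2u$ tips a \emph{territory}, which initially consists of its head. We then process the tips one at a time, skipping any that have been declared spoiled.

To process $\omega$, we follow the edges of $K$ other than $e$, as seen from $\omega$, in order of increasing distance from $e$. If a query is not a collision, we add the new community to the territory of $\omega$. If it is a collision, we declare $\omega$ \emph{spoiled} and stop processing it. If the community that was hit lies in the territory of another of the $2u$ tips, we declare that tip spoiled as well.

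Every step of this procedure is a genuine query. Indeed, while $\omega$ is unspoiled, the only revealed doors of a community in its territory are the door through which it was entered and those used for earlier edges of $K$ at the same vertex. By Lemmas~\ref{lem:doors} and~\ref{lem:K}, the next edge uses a different door.

Suppose that $\omega$ is unspoiled at the end of the stage. By Lemma~\ref{lem:K}, the $2m$ points $\omega\cdot a$, $a\in A$, are then tips, and their heads are distinct communities in the territory of $\omega$. They lie within distance $L$ of $\omega$. Territories are disjoint, and each collision spoils at most two tips. So if there are fewer than $u/4$ collisions, then each of $x$ and $y$ retains at least $u/2$ unspoiled tips, which produce at least $um=u_{j+1}$ new tips. We keep exactly $u_{j+1}$ on each side, and stage $j+1$ succeeds.

The stage makes at most $2uN^{1/20}$ queries. As $u_k=N^{1/2+o(1)}$, all stages together make at most $N^{0.55+o(1)}$ queries. Thus \eqref{eq:coll} is at most $N^{-1/3}$ throughout. The conditional probability of $u/4$ or more collisions is at most
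\[
\binom{\lfloor2uN^{1/20}\rfloor}{u/4}N^{-u/12}\le\bigl(24\,N^{1/20-1/3}\bigr)^{u/4}\le N^{-u/16}\le N^{-6}.
\]
Since $k$ is fixed, stage $k$ succeeds with probability $1-O(N^{-2.7})$.

\head{Joining the neighborhoods}
Now let $u=u_k$, so that $u\ge50\sqrt{N\log N}$. Let $X$ and $Y$ be the final sets of tips for $x$ and $y$. Fix $g\in G\setminus C'$. The points $\omega\cdot t$, $\omega\in X$, lie in distinct unrevealed exit doors.

Call the points $\omega'\cdot tg$, $\omega'\in Y$, \emph{targets}. The edges $C$ and $tgt^{-1}C$ are distinct and have the common head $tG$. By Lemma~\ref{lem:doors}, the entrance door of $\omega'\cdot tg$ therefore differs from that of $\omega'\cdot t$. So the targets lie in distinct unrevealed entrance doors.

Query $\tau(\omega\cdot t)$ for $u/2$ tips $\omega\in X$ in turn. Each query reveals one entrance door, so at least $u/2$ targets are available at every step. Each outcome is thus a target with conditional probability at least $u/(2N)$, and the probability that no target is hit is at most
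\[
\Bigl(1-\frac u{2N}\Bigr)^{u/2}\le\exp\Bigl(-\frac{u^2}{4N}\Bigr)\le N^{-3}.
\]
If a target is hit, then $\omega\cdot t^2=\omega'\cdot tg$ for some $\omega\in X$ and $\omega'\in Y$. Hence $\dist(\omega,\omega')=O(1)$, which proves \eqref{eq:pair}. \qed

\subsection{Proof of Proposition~\ref{prop:local}}

If $\gamma\in G\setminus\{1\}$, then $\bar\gamma\ne1$ for large $n$, and $\gamma$ has no fixed point. Suppose that $\gamma\notin G$. Fix $x\in\Omega$, declare its community visited, and follow the path from $G$ to $\gamma G$ as seen from $x$. By Lemma~\ref{lem:doors}, each step is a query until the first collision. If there is no collision, then $x\cdot\gamma$ lies in a different community from $x$. So $x\cdot\gamma=x$ has probability at most $|\gamma|N^{-0.9}$, and Markov's inequality completes the proof. \qed

\section{Proof of results on hyperbolic manifolds}\label{s:hyp}

Let $M$ be as in Theorem~\ref{thm:cover}. We find a finite-index subgroup of $\pi_1(M)$ that satisfies Assumption~\ref{asmp} with $h=d-1$, and then deduce the remaining results.

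\subsection{The splitting and its finite quotients}

We use special cube complexes only through the following known facts.

\begin{theorem}[Haglund and Wise \cite{HW1}; Wise \cite{Wi}]\label{thm:HW}
An infinite word-hyperbolic virtually special group has a finite-index subgroup $\Gamma_0$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $\Gamma_0$ embeds in $\mathrm{GL}_r(\Z)$ for some $r$.
\item Every quasiconvex subgroup of $\Gamma_0$ is a retract of a finite-index subgroup of $\Gamma_0$.
\item $\Gamma_0$ acts on a tree $T_0$ without inversions and without a global fixed point, with one orbit of edges and quasiconvex edge stabilizers.
\end{enumerate}
\end{theorem}

Here (iii) is the first nontrivial splitting in the hierarchy obtained by cutting along hyperplanes. Properties (i) and (ii) pass to finite-index subgroups. We take $\Gamma_0\le\pi_1(M)$ as in this theorem.

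\begin{lemma}[Small separating quotients]\label{lem:sep}
Let $\Gamma\le\mathrm{GL}_r(\Z)$ be finitely generated, and let $C$ be a retract of a finite-index subgroup $\Gamma_1$. Then Assumption~\ref{asmp}(C) holds for some $\kappa$.
\end{lemma}

\begin{proof}
Let $\rho\colon\Gamma_1\to C$ be the retraction. Since $\Gamma_1$ has finite index, $|\rho(\gamma)|=O(|\gamma|)$ for $\gamma\in\Gamma_1$. There is thus an integer $q=e^{O(R)}$ such that, for $|\gamma|\le R$, the entries of $\gamma$, and of $\rho(\gamma)$ when it is defined, are less than $q/2$ in absolute value. Let
\[
H=\{\gamma\in\Gamma_1\colon\gamma\equiv\rho(\gamma)\equiv I\pmod q\}.
\]
This subgroup is normal in $\Gamma_1$, of index at most $q^{2r^2}$.

Let $|\gamma|\le R$. If $\gamma\in cH$ with $c\in C$, then $\gamma\in\Gamma_1$ and $\gamma\equiv c\equiv\rho(\gamma)$ modulo $q$. So $\gamma=\rho(\gamma)\in C$. Likewise, $\gamma\in H$ forces $\gamma=1$. Finally, $H$ has at most $[\Gamma:\Gamma_1]$ conjugates in $\Gamma$, so their intersection has index $e^{O(R)}$. Let $\bG$ be the quotient by this intersection.
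\end{proof}

\begin{lemma}[A non-separating edge]\label{lem:hnn}
Some finite-index subgroup $\Gamma\le\Gamma_0$ has the form \eqref{eq:hnn} with $C$ quasiconvex.
\end{lemma}

\begin{proof}
As $\Gamma_0$ is finitely generated and fixes no point of $T_0$, some $g\in\Gamma_0$ translates along an axis in $T_0$ \cite{Se}. Apply Lemma~\ref{lem:sep} to an edge stabilizer. It gives a finite-index normal subgroup $\Gamma$ such that the edges in two consecutive periods of the axis lie in distinct $\Gamma$-orbits. Since $g$ normalizes $\Gamma$, any two consecutive edges of the axis lie in distinct $\Gamma$-orbits.

The axis therefore projects to an infinite non-backtracking walk in the finite graph $\Gamma\backslash T_0$, so this graph has a cycle. An edge on the cycle is non-separating, and gives an HNN splitting of $\Gamma$ over its edge group. That group has finite index in an edge stabilizer of $\Gamma_0$, so it is quasiconvex.
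\end{proof}

From now on, $\Gamma$ is this group. Fix $o\in\HH^d$, write $d_\HH$ for hyperbolic distance, and put $\ell(\gamma)=d_\HH(o,\gamma o)$. The \v{S}varc--Milnor lemma gives $|\gamma|\le\kappa(\ell(\gamma)+1)$ for large $\kappa$, and Lemma~\ref{lem:sep} gives (C).

\subsection{The geometry of the splitting}

Let $Z$ be the closed convex hull of $Co$. By quasiconvexity, $Z$ lies within a bounded distance of $Co$. For $c_1,c_2\in C$, the vertices $c_1G=G$ and $t^jc_2G=t^jG$ are at distance $|j|$ in $T$. So $|c_1^{-1}t^jc_2|\ge|j|$, and
\begin{equation}\label{eq:far}
d_\HH(Z,t^jZ)\to\infty\qquad\text{as }|j|\to\infty.
\end{equation}

\begin{lemma}[Infinitely many doors]\label{lem:index}
Assumption~\ref{asmp}(A) holds.
\end{lemma}

\begin{proof}
The group $\Gamma$ is torsion-free and one-ended, so $C$ is infinite. Suppose that $[G:C]<\infty$. Since $t^{-1}Ct\le G$, a finite-index subgroup of $t^{-1}Ct$ lies in $C$. By induction, the same holds for $t^{-j}Ct^j$ for every $j\ge1$. A nontrivial element of $C\cap t^{-j}Ct^j$ is loxodromic, and its axis lies in both $Z$ and $t^{-j}Z$. This contradicts \eqref{eq:far}. The argument for $C'$ is the same, with $t$ replaced by $t^{-1}$.
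\end{proof}

\begin{lemma}[Half-spaces and half-trees]\label{lem:sides}
There are open half-spaces $U^+$ and $U^-$ such that $\gamma o\in U^\pm$ implies $\gamma G\in T^\pm$.
\end{lemma}

\begin{proof}
By cocompactness, there is $r_0$ with the following property. Any $\gamma,\gamma'\in\Gamma$ are joined by a path in the Cayley graph whose vertices $\beta$ all have $\beta o$ within distance $r_0$ of the segment $[\gamma o,\gamma'o]$.

By \eqref{eq:far}, we can fix $j\ge1$ such that $t^{\pm j}o$ is at distance more than $r_0+1$ from $Z$. Consider the shortest segment from $Z$ to $t^{\pm j}o$, and the hyperplane orthogonal to it at distance $r_0+1$ from $Z$. Let $U^\pm$ be the open half-space beyond this hyperplane. As $Z$ is convex, all of $U^\pm$ is at distance at least $r_0+1$ from $Z$.

If $\gamma o\in U^\pm$, then the path from $t^{\pm j}$ to $\gamma$ described above avoids $C$. Its projection to $T$ therefore does not cross $e$. Since $t^{\pm j}G\in T^\pm$, the claim follows.
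\end{proof}

\begin{lemma}[Packing half-spaces]\label{lem:pack}
Let $U$ be an open half-space and $V$ a closed half-space. There is $c_0>0$ such that, for every large $L$, there are at least $c_0e^{(d-1)L}$ elements $a\in\Gamma$ with $\ell(a)\le L$ whose translates $aV$ are pairwise disjoint subsets of $U$.
\end{lemma}

\begin{proof}
For a unit tangent vector $w$ at a point $p$, let $H_w$ be the open half-space into which $w$ points, bounded by the hyperplane through $p$ orthogonal to $w$. We claim that there is $r_1$ such that, for every $w$, some $\gamma\in\Gamma$ satisfies
\begin{equation}\label{eq:fit}
\gamma V\subset H_w,\qquad d_\HH(p,\gamma o)\le r_1.
\end{equation}
Pairs of fixed points of loxodromic elements of a cocompact lattice are dense among pairs of boundary points. Given $w$, choose such an element with attracting point in the open cap of $H_w$ and repelling point outside the closed cap of $V$. A high power $\gamma$ maps the closed cap of $V$ into the open cap of $H_w$. This remains true when $w$ is perturbed, and it implies $\gamma V\subset H_w$. So finitely many elements serve a compact set of vectors whose $\Gamma$-translates cover the unit tangent bundle. Translating proves the claim.

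Now let $w$ range over the outward unit normals of the sphere of radius $L-r_1$ about $o$. Seen from $o$, the cap of $H_w$ has angular radius $\theta$ with $\cos\theta=\tanh(L-r_1)$, so $\theta=O(e^{-L})$. The cap of $U$ is a fixed open subset of a $(d-1)$-sphere, and thus contains at least $c_0e^{(d-1)L}$ disjoint caps of this radius. The corresponding half-spaces are disjoint subsets of $U$. Applying \eqref{eq:fit} to each of them proves the lemma.
\end{proof}

We can now verify (B). Apply Lemma~\ref{lem:pack} with $U=U^+$ and $V=\HH^d\setminus U^-$, and let $P=\{\gamma\in\Gamma\colon\gamma G\in T^+\}$. By Lemma~\ref{lem:sides}, $Po\subset V$. So for the elements $a$ that we obtain, the sets $aPo$ are disjoint subsets of $U^+$. By Lemma~\ref{lem:sides} again, the sets $aP$ are disjoint subsets of $P$. They are unions of cosets of $G$, and hence the half-trees $aT^+$ are disjoint subsets of $T^+$. Thus Assumption~\ref{asmp} holds with $h=d-1$.

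\subsection{Proofs of Theorem~\ref{thm:cover} and Corollary~\ref{cor:count}}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We may assume that $\eta\le1/20$. Let $M_0=\Gamma\backslash\HH^d$, which is a finite cover of $M$, and take $n=\lceil v/\vol M_0\rceil$. When the random action is transitive, let $\Lambda$ be the stabilizer of a point, and put $M_v=\Lambda\backslash\HH^d$. This cover of $M_0$ has degree $N$, so \eqref{eq:sizes} gives the volume bounds.

The fiber over the base point of $M_0$ is $\Lambda\backslash\Gamma o$, which we identify with $\Omega$. The points $x$ and $x\cdot\gamma$ of this fiber are at distance at most $\ell(\gamma)$ in $M_v$. Every point of $M_v$ lies within $\diam M_0$ of the fiber. Hence
\[
\diam M_v\le\max_{x,y\in\Omega}\dist(x,y)+2\diam M_0,
\]
and Theorem~\ref{thm:action} gives the required bound whp.

Finally, a point of injectivity radius at most $r$ lies within $\diam M_0$ of some $x\in\Omega$ that is fixed by an element $\gamma\ne1$ with $\ell(\gamma)\le2r+2\diam M_0$. There are finitely many such $\gamma$. By Proposition~\ref{prop:local}, these points make up a proportion of the volume that tends to zero in probability. A diagonal argument over $r$ yields covers with all the stated properties.
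\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
For $d\ge4$, Burger, Gelander, Lubotzky and Mozes \cite{BGLM} proved that there are at most $v^{O(v)}$ hyperbolic $d$-manifolds of volume at most $v$. Together with \eqref{eq:moore}, this gives $\log\log\nu_d(D)\le(d-1)D+O(\log D)$.

For the lower bound, fix $\eta\le1/20$ and a closed arithmetic manifold $M$ of simplest type. Take $n=\lfloor\delta e^{(d-1)D}/D\rfloor$, with $\delta>0$ a small constant. By the previous proof, at least half of all choices of $\tau$ give a connected cover of diameter at most $D$.

\head{Counting covers}
The number of exit doors is $E=N/|\overline C|\ge N^{1-\eta}$, so $\tau$ has at least $E!\ge N^{0.9E}$ possible values. Two values give isomorphic actions only if they are conjugate under a $G$-equivariant permutation of $\Omega$. Such a permutation is determined by the image of one point in each community. Every community has at least $208$ exit doors, so there are at most $N^{E/208}$ such permutations. We thus obtain at least $\exp(N^{1-\eta})$ conjugacy classes of subgroups $\Lambda\le\Gamma$ with $\diam(\Lambda\backslash\HH^d)\le D$.

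\head{Counting isometry classes}
Fix one such $\Lambda$. Any subgroup of $\Gamma$ with an isometric quotient has the form $f\Lambda f^{-1}$ for an isometry $f$ of $\HH^d$. Up to conjugation in $\Gamma$, we may take $f$ in a fixed compact set $F$.

View isometries as matrices in $\mathrm O(d,1)$. The group $\Lambda$ is generated by elements $\lambda$ with $\ell(\lambda)\le2D+1$, and these have norm $O(e^{2D})$. Let $f_1,f_2\in F$ both conjugate $\Lambda$ into $\Gamma$, and put $\gamma_i=f_i\lambda f_i^{-1}$ for such a generator. Then
\[
\|\gamma_1^{-1}\gamma_2-I\|=O(e^{4D})\,\|f_1-f_2\|.
\]
If $\|f_1-f_2\|\le e^{-5D}$ and $D$ is large, the discreteness of $\Gamma$ forces $\gamma_1=\gamma_2$ for every generator. As $F$ can be covered by $e^{O(D)}$ sets of diameter $e^{-5D}$, each isometry class arises from at most $e^{O(D)}$ conjugacy classes.

It follows that $\nu_d(D)\ge\exp(N^{1-\eta}-O(D))$, and so
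\[
\log\log\nu_d(D)\ge(1-\eta)(d-1)D-O(\log D).
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\end{document}
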